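\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\R{\mathbb R}
\def\cP{\mathcal P}
\def\cSM{\mathcal{SM}}
\def\sE{{\sf E}}
\def\sD{{\sf D}}
\def\sR{{\sf R}}
\def\sM{{\sf M}}
\def\dv{\operatorname{div}}
\def\supp{\operatorname{supp}}
\def\ve{\varepsilon}
\newcommand{\subs}[1]{\bigskip\noindent{\bf #1}\par\nopagebreak\noindent\ignorespaces}

\begin{document}

\title[The Planar Verigin Problem]
{The Planar Verigin Problem for a Gas Drop:\\ Global Regularity for Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35R35, 35Q35, 76S05, 49Q22, 35B40}
\keywords{Verigin problem, Darcy's law, surface tension, global regularity, displacement convexity, convergence to equilibria}

\begin{abstract}
The Verigin problem with surface tension is studied in the plane, for gases whose permeability is inversely proportional to the density. It is shown that a drop of ideal gas in vacuum never develops a singularity: every solution is global, smooth and strictly convex, and converges exponentially to a disc. No smallness or symmetry is assumed. The semiflow is a contraction in the Wasserstein distance, and it extends to all initial measures with finite second moment, which become smooth at once. For polytropic gases, existence, uniqueness and convergence of global weak solutions are proved. For the two-phase problem, global regularity and convergence are obtained for drops arbitrarily far from equilibrium, provided the pressure of the surrounding gas is small.
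\end{abstract}

\maketitle

\section{Introduction}

\noindent
The Verigin problem describes compressible fluids in a porous medium which are separated by an interface with surface tension. Pr\"uss and Simonett \cite{PS18} proved local well-posedness and identified the stable equilibria; see \cite{PSW19} for the effect of gravity. They also showed that a solution is global and approaches the set of equilibria \emph{if} its norms remain bounded and its interface does not degenerate. Their theory does not tell which solutions starting far from equilibrium have these properties.

As far as we know, no such result is available for closed interfaces without symmetry, neither for this problem nor for its incompressible relatives. Global classical solutions of the Hele-Shaw, Muskat and Mullins--Sekerka problems have been constructed near circles and spheres, e.g.\ in \cite{Che93,CP93,PS16}. The Mullins--Sekerka flow does not preserve convexity \cite{May93}, and the recent regularity theorem \cite{FJM26} for its weak solutions applies only after a waiting time. For large data, weak solutions can be built by optimal transport, following Otto \cite{Ott98}. This is done in \cite{CL21,JKM21} for incompressible fluids, where the Laplace--Young law is recovered under an assumption of energy convergence, and in \cite{KLM} for the Verigin problem with phase transition. These constructions give neither uniqueness nor regularity.

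The purpose of this paper is to settle the question for a planar gas drop. We use Darcy's law in the form $\varrho u=-k\nabla P$, where $\varrho$ is the density, $u$ the velocity, $P$ the pressure and $k$ a constant. We prove the following.
\begin{itemize}
\item[{\bf (A)}] For a drop of \emph{ideal gas} in vacuum, none of the obstructions to global existence listed in \cite{PS18} occurs. Every solution is global and smooth, and tends to a disc. Even an arbitrary measure with finite second moment turns instantly into a smooth, strictly convex drop (Theorem~\ref{thm:main}).
\item[{\bf (B)}] For a drop of \emph{polytropic gas} in vacuum, each such measure generates exactly one global weak solution. The Laplace--Young law holds without any defect, and the Wasserstein distance of two solutions is nonincreasing (Theorem~\ref{thm:weak}).
\item[{\bf (C)}] For the \emph{two-phase} problem of \cite{PS18} with ideal gases and without phase transition, drops arbitrarily far from equilibrium stay smooth and converge, if the ambient pressure is small enough (Theorem~\ref{thm:two}).
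\end{itemize}
Thus (A) is an analogue of the Gage--Hamilton theorem \cite{GH86} for a nonlocal flow of third order.

The reason behind these results is that the pressure of a gas has a sign. A drop in vacuum is therefore convex, and its surface energy is the perimeter of the convex hull of $\supp\varrho$. In the plane this functional turns out to be displacement convex. In differential form this says that the dissipation of energy is a second Lyapunov functional (Theorem~\ref{thm:id}). Unlike the energy, the dissipation controls small scales. Most of the work consists in deducing from it that no vacuum forms and that the interface stays smooth.

Displacement convexity of the internal energy is due to McCann \cite{McC97}. The bulk part of our dissipation identity is the classical computation for the Fisher information, cf.\ \cite{BE85}, and the pointwise bounds use the methods of Nash \cite{Nas58} and Moser \cite{Mos64}. A related energy was used by Zaal \cite{Zaa12} to treat radially symmetric osmotic swelling as a gradient flow.

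Section 2 contains the models, and Section 3 the dissipation identity and the convexity of the energy. Classical and weak solutions are constructed in Section 4. Section 5 is devoted to a priori estimates, from which (A) and (C) are derived in Section 6.

Throughout, $\Gamma\subset\R^2$ is a Jordan curve with interior $\Omega_1$, arclength $s$, counterclockwise tangent $\tau$, outer normal $\nu$, curvature $\kappa$ and normal velocity $V$. Thus $\tau_s=-\kappa\nu$, and circles have $\kappa>0$. A dot denotes the normal time derivative $\partial_t+V\partial_\nu$, so that
\begin{equation}\label{kin}
\dot\nu=-V_s\tau,\qquad \dot\kappa=-V_{ss}-\kappa^2V,\qquad (ds)\dot{}=\kappa V\,ds .
\end{equation}
In the two-phase problem, $\Gamma$ lies in a bounded smooth domain $\Omega$, and $\Omega_2=\Omega\setminus\bar\Omega_1$. We write $|z|_q$ for the $L_q$-norm of a function on its domain and $\bar z$ for its mean value.

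\section{Modeling}

\subs{2.1 The equations}
In each phase we have
$$\partial_t\varrho+\dv(\varrho u)=0,\qquad \varrho u=-k\nabla P,\qquad P=c\varrho^r,$$
with constants $k,c>0$ and $r\ge1$. This is the model of \cite{PS18} with permeability $k/\varrho(P)$, which means that the friction is proportional to the moving mass. The case $r=1$ is the isothermal ideal gas. There is no phase transition, so $V=u\cdot\nu$ on both sides of $\Gamma$. The Laplace--Young law reads $P_1-P_2=\sigma\kappa$ with $\sigma>0$.

\subs{2.2 Two ideal gases}
Let $r=1$ in both phases and set $d_i=k_ic_i$. We replace $\varrho_i$ by $c_i\varrho_i/\sigma$ and scale time so that $d_1=1$. Then $u_i=-d_i\nabla\log\varrho_i$, and for $i=1,2$
\begin{equation}\label{V2}
\begin{aligned}
\partial_t\varrho_i-d_i\Delta\varrho_i&=0 &&\mbox{in }\Omega_i(t),\\
\partial_\nu\varrho_2&=0 &&\mbox{on }\partial\Omega,\\
\varrho_1-\varrho_2&=\kappa &&\mbox{on }\Gamma(t),\\
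\varrho_iV+d_i\partial_\nu\varrho_i&=0 &&\mbox{on }\Gamma(t).
\end{aligned}
\end{equation}

\subs{2.3 A drop in vacuum}
If the second phase is absent, no container is needed, and after scaling we obtain
\begin{equation}\label{V1}
\begin{aligned}
\partial_t\varrho-\Delta\varrho^r&=0 &&\mbox{in }\Omega_1(t),\\
\varrho^r&=\kappa &&\mbox{on }\Gamma(t),\\
\varrho V+\partial_\nu\varrho^r&=0 &&\mbox{on }\Gamma(t).
\end{aligned}
\end{equation}
We assume $r=1$ except in Sections 3.3 and 4.2. Then \eqref{V1} is \eqref{V2} with $\varrho_1=\varrho$ and $\varrho_2=0$. We treat the two problems together; for \eqref{V1}, all terms with index $2$ are to be omitted.

\section{Thermodynamical Properties}

\noindent
In Sections 3.1 and 3.2 we consider smooth solutions with positive densities.

\subs{3.1 The available energy}
The masses $\sM_i=\int_{\Omega_i}\varrho_i\,dx$ are conserved. The available energy and its dissipation are
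$$\sE=\sum_i\int_{\Omega_i}\varrho_i\log\varrho_i\,dx+|\Gamma|,\qquad
\sD=\sum_i\sD_i,\qquad \sD_i=\frac1{d_i}\int_{\Omega_i}\varrho_i|u_i|^2\,dx .$$
With the upper sign for $i=1$ and the lower sign for $i=2$, we have
\begin{equation}\label{ent}
\frac{d}{dt}\int_{\Omega_i}\varrho_i\log\varrho_i\,dx=-\int_{\Omega_i}\varrho_i\dv u_i\,dx=-\sD_i\mp\int_\Gamma\varrho_iV\,ds .
\end{equation}
Hence $\sE'=-\sD$. By Jensen's inequality and the isoperimetric inequality,
\begin{equation}\label{jensen}
\int_{\Omega_1}\varrho_1\log\varrho_1\,dx+|\Gamma|\ \ge\ \sM_1\log\frac{\sM_1}{|\Omega_1|}+|\Gamma|\ \ge\ \sM_1\log\frac{4\pi\sM_1}{|\Gamma|^2}+|\Gamma| .
\end{equation}
So an upper bound for the left-hand side bounds $|\Gamma|$ from above and $|\Omega_1|$ from below. Since $\int_\Gamma\kappa\nu\,ds=\int_\Gamma\nu\,ds=0$, the barycentre $b$ of $\varrho_1$ satisfies
\begin{equation}\label{bary}
\sM_1b'=\int_{\Omega_1}\varrho_1u_1\,dx=-\int_\Gamma\varrho_1\nu\,ds=-\int_\Gamma(\varrho_2-\bar\varrho_2)\nu\,ds .
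\end{equation}

\subs{3.2 The evolution of the dissipation}
Fix a phase and drop its index. The material derivative $D_t=\partial_t+u\cdot\nabla$ satisfies $D_t\log\varrho=-\dv u$. As $\nabla u$ is symmetric, taking the gradient gives $\varrho D_tu=d\dv(\varrho\nabla u)$. The phase is transported by $u$, and therefore
$$\frac12\sD_i'=-\int_{\Omega_i}\varrho|\nabla u|^2\,dx+\int_{\partial\Omega_i}\varrho\,u\cdot\partial_nu\,ds,$$
where $n$ is the outer normal of $\Omega_i$. On $\Gamma$ write $u=V\nu+w\tau$. Then $\tau\cdot u_s=w_s+\kappa V$ and $\nu\cdot u_s=V_s-\kappa w$. Using the symmetry of $\nabla u$ again, we find
$$u\cdot\partial_\nu u=V(\dv u-w_s-\kappa V)+w(V_s-\kappa w).$$
Moreover $\varrho\dv u=-D_t\varrho=-\dot\varrho-w\varrho_s$. An integration by parts yields
$$\int_\Gamma\varrho\,u\cdot\partial_\nu u\,ds=\int_\Gamma\big(-V\dot\varrho+2\varrho wV_s-\kappa\varrho(V^2+w^2)\big)\,ds .$$
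On $\partial\Omega$ the same computation gives $u\cdot\partial_nu=-\kappa_{\partial\Omega}|u|^2$.

Now subtract the integral over $\Gamma$ for the second phase from that for the first, and put $j=\varrho_1w_1-\varrho_2w_2$. By $\varrho_1-\varrho_2=\kappa$ and \eqref{kin}, the terms $\kappa^2V^2$ cancel, and what remains is
$$\int_\Gamma\big(-V_s^2+2jV_s-(\varrho_1-\varrho_2)(\varrho_1w_1^2-\varrho_2w_2^2)\big)\,ds .$$
Finally, $(\varrho_1-\varrho_2)(\varrho_1w_1^2-\varrho_2w_2^2)=j^2-\varrho_1\varrho_2(w_1-w_2)^2$. With the abbreviation
$$\sR=\sum_i\int_{\Omega_i}\varrho_i|\nabla u_i|^2\,dx+\int_\Gamma(V_s-j)^2\,ds,$$
we have proved the following identity.

\begin{thm}\label{thm:id}
Smooth positive solutions of \eqref{V2} satisfy
\begin{equation}\label{id}
\frac12\sD'+\sR=\int_\Gamma\varrho_1\varrho_2(w_1-w_2)^2\,ds-\int_{\partial\Omega}\kappa_{\partial\Omega}\,\varrho_2|u_2|^2\,ds .
\end{equation}
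For a drop of ideal gas in vacuum, $\sD'=-2\sR\le0$.
\end{thm}

The equations are invariant under $\varrho\mapsto\lambda\varrho(\lambda^2t,\lambda x)$. This scaling divides $|\Gamma|$ by $\lambda$ but multiplies $\sD$ by $\lambda$. So $\sD$ is a subcritical quantity.

\subs{3.3 Displacement convexity}
Let $r\ge1$ and $\sM>0$. We denote by $\cP$ the space of nonnegative measures on $\R^2$ with mass $\sM$ and finite second moment, with the quadratic Wasserstein distance $W$. Let $U(\varrho)=\varrho\log\varrho$ if $r=1$, and $U(\varrho)=\varrho^r/(r-1)$ if $r>1$. For $\mu=\varrho\,dx\in\cP$ set
$$\sE(\mu)=\int U(\varrho)\,dx+\ell(\supp\mu),\qquad \ell(K)=\int_{S^1}\sup_{x\in K}x\cdot e\;de,$$
and let $\sE(\mu)=\infty$ if $\mu$ has no density. By Cauchy's formula, $\ell(K)$ is the perimeter of the convex hull of $K$. So for convex drops $\sE$ is the available energy.

Let $\gamma$ be \emph{any} coupling of two compactly supported measures $\mu_0,\mu_1\in\cP$, and let $\mu_\theta$ be its image under $(x,y)\mapsto(1-\theta)x+\theta y$. Then $\supp\mu_\theta\subset(1-\theta)\supp\mu_0+\theta\supp\mu_1$. Since $\ell$ is monotone and linear with respect to Minkowski addition,
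$$\ell(\supp\mu_\theta)\le(1-\theta)\,\ell(\supp\mu_0)+\theta\,\ell(\supp\mu_1),\qquad 0\le\theta\le1 .$$
Each function $\mu\mapsto\sup_{\supp\mu}x\cdot e$ is lower semicontinuous on $\cP$ and is bounded below by $b\cdot e$, where $b$ is the barycentre of $\mu$. By Fatou's lemma $\ell(\supp\mu)$ is lower semicontinuous. The internal energy is lower semicontinuous and convex along generalized geodesics \cite[Section 9.3]{AGS08}. Hence $\sE$ has both of these properties.

As in \eqref{jensen}, we have $\sE(\mu)\ge\pi R^2U(\sM/\pi R^2)+2\pi R$, where $2\pi R=\ell(\supp\mu)$. Equality holds only for constant densities on discs. The right-hand side is strictly convex in $R$ and tends to infinity as $R\to0$ and as $R\to\infty$. Therefore $\ell(\supp\mu)$ is bounded on sublevel sets of $\sE$, and for each barycentre $\sE$ has exactly one minimizer. It is the \emph{equilibrium disc}, with constant density $\varrho_*$ and radius $R_*$ given by
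$$\pi R_*^2\varrho_*=\sM,\qquad \varrho_*^r=1/R_* .$$

\section{Well-Posedness}

\subs{4.1 The local semiflows}
We use the $L_p$-setting of \cite{PS18}, which requires $p>4$, and we fix $p=9/2$. The state manifold $\cSM$ of \eqref{V2} consists of all $(\varrho_1,\varrho_2,\Gamma)$ such that $\Gamma\subset\Omega$ is a Jordan curve of class $W^{4-3/p}_p$, the densities $\varrho_i\in W^{2-2/p}_p(\Omega_i)$ are positive on $\bar\Omega_i$, and the last three lines of \eqref{V2} hold with some $V\in W^{2-6/p}_p(\Gamma)$. Nearby curves are written as normal graphs with height $h$ over a smooth curve $\Sigma$, and densities are pulled back by the Hanzawa transform. Convergence in $\cSM$ means convergence of $h$, $\varrho_i$ and $V$ in the norms just named. The state manifold of \eqref{V1} is defined in the same way and is also denoted by $\cSM$.

\begin{prop}\label{prop:loc}
Problems \eqref{V2} and \eqref{V1} generate local semiflows on their state manifolds. Each solution exists on a maximal interval $[0,t_+)$ and is smooth up to the boundary for $t>0$. If its orbit is relatively compact in $\cSM$, then $t_+=\infty$.
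\end{prop}

\begin{proof}
For \eqref{V2} the local semiflow is given by \cite[Section 4.3 and Theorem 6.1]{PS18}. The constitutive functions there are defined for all real pressures; this is achieved by changing ours outside a compact subinterval of $(0,\infty)$.

That proof is a contraction argument based on maximal regularity of the principal linearization. For \eqref{V1} the nonlinear terms are among those for \eqref{V2}, and the principal linearization is the one-phase Stefan problem with surface tension,
$$\partial_tv-\Delta v=f\ \mbox{ inside }\Sigma,\qquad v+\Delta_\Sigma h=g,\quad \partial_th+c_0\partial_\nu v=f_h\ \mbox{ on }\Sigma .$$
Here $c_0>0$ is a smooth function close to $1/\varrho(0)$, and the boundary symbol is $\lambda+c_0\xi^2(\lambda+\xi^2)^{1/2}$. By \cite[Sections 2 and 3]{DPZ08} this problem has maximal regularity in the same spaces as in \cite{PS18}, namely
$$v\in H^1_p(L_p)\cap L_p(H^2_p),\qquad h\in W^{3/2-1/2p}_p(L_p)\cap W^{1-1/2p}_p(H^2_p)\cap L_p(W^{4-1/p}_p).$$
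The compatibility conditions are $v+\Delta_\Sigma h=g$ and $f_h-c_0\partial_\nu v\in W^{2-6/p}_p(\Sigma)$ at $t=0$. Hence the same contraction argument applies.

Smoothness in time follows from the parameter trick \cite[Chapter 9]{PS16}. Indeed, $(v,h)(\lambda t)$ solves the transformed problem with $\partial_t$ replaced by $\lambda^{-1}\partial_t$, so by the implicit function theorem it depends smoothly on $\lambda$ near $1$. Thus, for $t>0$, $(v,h)$ is smooth in time with values in $C^{k+\alpha}\times C^{k+2+\alpha}$, where $k=1$ and $\alpha=1-4/p$. At fixed time, the heat equation and the flux condition form an elliptic oblique derivative problem, and Schauder theory gives $v\in C^{k+1+\alpha}$. The curvature condition then gives $h\in C^{k+3+\alpha}$. Both depend smoothly on time, and we conclude by induction on $k$.

The last assertion holds because the existence time is locally bounded from below on $\cSM$.
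\end{proof}

\subs{4.2 Global weak solutions}
Let $r\ge1$. A curve $\mu\in C([0,\infty);\cP)$, with $\mu_t=\varrho(t)\,dx$ for a.e.\ $t$, is called a \emph{weak solution} of \eqref{V1} if there is a Borel vector field $u$ with the following properties.
\begin{itemize}
\item[{\bf (a)}] $\int\varrho|u|^2dx\in L_{1,loc}(0,\infty)$, and $\partial_t\varrho+\dv(\varrho u)=0$ in $\mathcal D'((0,\infty)\times\R^2)$.
\item[{\bf (b)}] For a.e.\ $t$, the function $P=\varrho(t)^r$ is integrable and vanishes outside a bounded connected Lipschitz domain $G=G(t)$, and
\begin{equation}\label{weak}
\int\varrho u\cdot\xi\,dx=\int P\dv\xi\,dx-\int_{\partial G}\tau\cdot\xi_s\,ds,\qquad \xi\in C_c^\infty(\R^2;\R^2).
\end{equation}
\end{itemize}
Global classical solutions, extended by zero, are weak solutions.

We draw some consequences of \eqref{weak}. Test fields supported in $G$ show that $P\in W^1_1(G)$ and $\nabla P=-\varrho u$. General test fields then give $\int_{\partial G}\tau\cdot\xi_s\,ds=\int_{\partial G}P\,\xi\cdot\nu\,ds$, that is, $\tau_s=-P\nu$. Hence $\partial G$ is of class $C^1$ with curvature $\kappa=P\ge0$. An inner boundary curve would have total curvature $-2\pi$, so there is none, and $G$ is convex. Away from $\supp\mu_t$ the boundary is straight, so $\bar G$ is the convex hull of $\supp\mu_t$. Moreover $\varrho^{r-1/2}\in H^1_2(G)$, because $\sqrt\varrho\,u\in L_2$. Thus $\varrho\in L_q(G)$ and $\kappa\in L_q(\partial G)$ for all $q<\infty$.

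\begin{thm}\label{thm:weak}
Let $r\ge1$. For each $\mu_0\in\cP$, problem \eqref{V1} has exactly one weak solution with initial value $\mu_0$. It converges in $\cP$ to the equilibrium disc $\mu_*$ with the barycentre of $\mu_0$, and
\begin{equation}\label{decay}
\sE(\mu_t)-\sE(\mu_*)\le W^2(\mu_0,\mu_*)/2t,\qquad t>0 .
\end{equation}
For any two weak solutions, $W(\mu_t,\tilde\mu_t)$ is nonincreasing.
\end{thm}

\begin{proof}
The functional $\sE$ is bounded below, lower semicontinuous and convex along generalized geodesics, and its domain is dense in $\cP$. For such functionals, \cite[Theorems 4.0.4, 11.1.3, 11.2.1]{AGS08} state the following. There is exactly one curve $\mu\in C([0,\infty);\cP)$ starting at $\mu_0$ which is locally absolutely continuous for $t>0$ and satisfies
\begin{equation}\label{evi}
\frac12\frac{d}{dt}W^2(\mu_t,\eta)\le\sE(\eta)-\sE(\mu_t)\quad\mbox{for a.e. }t,\ \mbox{whenever }\sE(\eta)<\infty .
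\end{equation}
These curves form a contraction semigroup and obey \eqref{decay}. They satisfy (a) with a field $u$ which, for a.e.\ $t$, lies in the closure of the gradients in $L_2(\mu_t)$. Moreover, $-u$ belongs to the subdifferential of $\sE$ at $\mu_t$, and its norm is the metric slope of $\sE$ there. We show that these curves are precisely the weak solutions.

\smallskip\noindent
{\bf (i)} \emph{Weak solutions satisfy \eqref{evi}.} Let $K$ be the convex hull of $\supp\eta$. By Brenier's theorem the optimal map from $\mu_t$ to $\eta$ is the gradient of a convex function $\varphi$, which can be chosen finite on $\R^2$ with $\nabla\varphi\in K$ a.e. By \cite[Theorems 8.3.1, 8.4.7 and Remark 8.4.8]{AGS08}, $\mu$ is locally absolutely continuous and, for a.e.\ $t$,
$$\frac12\frac{d}{dt}W^2(\mu_t,\eta)=\int\varrho u\cdot(x-\nabla\varphi)\,dx=\int_G\nabla P\cdot(\nabla\varphi-x)\,dx .$$
The gradient of a mollification $\varphi_\ve$ still takes values in $K$. The normal $\nu$ maps the nonnegative measure $\kappa\,ds$ to arclength on $S^1$. Therefore
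\begin{align*}
\int_G\nabla P\cdot(\nabla\varphi_\ve-x)\,dx&=\int_{\partial G}(\nabla\varphi_\ve-x)\cdot\nu\,\kappa\,ds-\int_GP(\Delta\varphi_\ve-2)\,dx\\
&\le\ell(K)-\ell(G)-\int_GP(\Delta\varphi_\ve-2)\,dx .
\end{align*}
Let $A$ be the Aleksandrov Hessian of $\varphi$. By Fatou's lemma we may let $\ve\to0$ and replace $\Delta\varphi_\ve$ by $\operatorname{tr}A$. Now $\operatorname{tr}A-2\ge\log\det A$, and $\lambda\mapsto e^\lambda U(e^{-\lambda}\varrho)$ is convex with slope $-P$ at $0$. So $\mu_t$-a.e.
$$-P(\operatorname{tr}A-2)\le U(\varrho/\det A)\det A-U(\varrho).$$
By McCann's change of variables formula \cite[Theorem 4.4]{McC97}, the first term on the right integrates to the internal energy of $\eta$. This proves \eqref{evi}.

\smallskip\noindent
{\bf (ii)} \emph{The solution of \eqref{evi} satisfies} (b). Fix a time at which $u$ has the properties listed above. Let $G$ be the interior of the convex hull of $\supp\mu_t$, and denote the right-hand side of \eqref{weak} by $\Lambda(\xi)$. For small $|h|$ let $\mu^h$ be the image of $\mu_t$ under $x+h\xi(x)$. Its support is enclosed by the image of $\partial G$. The convex hull of a closed curve has perimeter at most the length of that curve. Hence
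$$\sE(\mu^h)\le\sE(\mu_t)-h\Lambda(\xi)+o(h),\qquad W(\mu^h,\mu_t)\le|h|\,\|\xi\|,$$
where $\|\cdot\|$ is the norm of $L_2(\mu_t)$. Since $\|u\|$ is the metric slope, we get $|\Lambda(\xi)|\le\|u\|\,\|\xi\|$. Thus $\Lambda$ is represented by some $\tilde u\in L_2(\mu_t)$ with $\|\tilde u\|\le\|u\|$.

If $\xi$ is the gradient of a test function, then $x+h\xi$ is an optimal map. The subdifferential inequality then gives $\sE(\mu^h)\ge\sE(\mu_t)-h\int\varrho u\cdot\xi\,dx+o(h)$, and so $\Lambda(\xi)=\int\varrho u\cdot\xi\,dx$. Hence $u$ is the orthogonal projection of $\tilde u$ onto the closure of the gradients. As $\|\tilde u\|\le\|u\|$, we obtain $\tilde u=u$, which is \eqref{weak}.

\smallskip\noindent
{\bf (iii)} \emph{Convergence.} Choosing $\xi$ constant near $\bar G$ shows that the barycentre is conserved. By \eqref{decay} and Section 3.3, the supports of $\mu_t$, $t\ge1$, lie in a fixed ball, and every limit point minimizes $\sE$. Therefore $\mu_t\to\mu_*$.
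\end{proof}

\section{A Priori Estimates}

\noindent
In this section $r=1$. We consider a solution of \eqref{V2} or \eqref{V1} from Proposition~\ref{prop:loc} on an interval $[0,T]$. For some $L\ge1$ we impose the conditions
\begin{itemize}
\item[{\bf (H1)}] $\Gamma(t)\subset\bar B(0,L)$, \ $|\Gamma(t)|\le L$, \ $|\Omega_1(t)|\ge1/L$, \ $1/L\le\sM_1\le L$;
\item[{\bf (H2)}] $\varrho_2\le\delta:=1/(2L^4)$ and $\bar B(0,3L)\subset\Omega$, in the case of \eqref{V2};
\item[{\bf (H3)}] $\sD(t)\le L$;
\item[{\bf (H4)}] $\int_0^T\sR\,dt\le L$.
\end{itemize}
Unless stated otherwise, the constants $c,C>0$ depend only on $L$, $d_2$ and $\Omega$. They never depend on $T$.

\subs{5.1 The geometry of the interface}
Assume (H1) and (H2). Then $\kappa\ge-\delta$, and we claim that
\begin{equation}\label{conv}
(y-x)\cdot\nu(x)\le\delta L^2,\qquad x,y\in\Gamma .
\end{equation}
Measure arclength from $x$, let $y$ have parameter $s$, and let $\vartheta$ be the primitive of $\kappa$ with $\vartheta(0)=0$. Then
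$$(y-x)\cdot\nu(x)=-\int_0^s\sin\vartheta=\int_s^{|\Gamma|}\sin\vartheta .$$
The function $\vartheta$ runs from $0$ to $2\pi$, and it decreases by at most $\delta L$ on any interval. If $\vartheta(s)\le\pi$, then $\sin\vartheta\ge-\delta L$ on $[0,s]$. Otherwise $\sin\vartheta\le\delta L$ on $[s,|\Gamma|]$. In both cases \eqref{conv} follows.

The inradius of a convex set is at least its area divided by its perimeter. So the convex hull of $\Gamma$ contains a disc $B(x_0,L^{-2})$, and \eqref{conv} gives $(x-x_0)\cdot\nu(x)\ge1/(2L^2)$ on $\Gamma$. Hence $\Gamma$ is a radial graph about $x_0$, with Lipschitz constant at most $C$ and radius at least $c$. A map which is piecewise affine on the rays from $x_0$ sends $\Gamma$ to $\partial B(0,2L)$, is the identity outside $B(0,3L)$, and has bi-Lipschitz constant at most $C$.

Consequently the trace, Poincar\'e, Sobolev, Gagliardo--Nirenberg and Trudinger inequalities hold on $\Omega_i(t)$ with uniform constants. In particular,
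\begin{equation}\label{trace}
|z-\bar z|_2+\int_{\partial\Omega_i}|z-\bar z|\,ds\le C|\nabla z|_1,\qquad z\in W^1_1(\Omega_i).
\end{equation}

\subs{5.2 The normal velocity}
The functionals $\sD$ and $\sR$ carry the weight $\varrho$, for which we have no lower bound yet. Nevertheless they control $V$, because $\Gamma$ has total curvature $2\pi$. Set
$$S_i=\int_{\partial\Omega_i}\varrho_i|u_i|^2\,ds,\qquad Q_i=\int_{\Omega_i}\varrho_i|u_i|^4\,dx .$$

\begin{lem}\label{lem:V}
Assume {\rm (H1)--(H3)}. Then for $0<t\le T$
$$|V|_\infty^2\le C(\sD+\sR),\qquad S_i\le C\big(\sD_i+\sqrt{\sD_i\sR}\big),\qquad Q_i\le C(1+\sR).$$
\end{lem}

\begin{proof}
Since $\varrho_iu_i=-d_i\nabla\varrho_i$, an integration by parts gives
$$Q_i=d_i\int_{\Omega_i}\varrho_i\dv(|u_i|^2u_i)\,dx\mp d_i\int_\Gamma\varrho_i|u_i|^2V\,ds\le C\sqrt{Q_i\sR}+C|V|_\infty S_i .$$
So $Q_i\le C(\sR+|V|_\infty S_i)$. The trace inequality for $\varrho_i|u_i|^2$ yields $S_i\le C(\sD_i+\sqrt{\sD_i\sR}+\sqrt{\sD_iQ_i})$. Combining these estimates with Young's inequality, we get
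\begin{equation}\label{S}
S_i\le C\big(\sD_i+\sqrt{\sD_i\sR}+\sD_i|V|_\infty\big).
\end{equation}
Next, $2\pi\le\int_\Gamma\varrho_1\,ds\le2\pi+\delta L$ and $\int_\Gamma\varrho_2\,ds\le\delta L$. Hence $\min_\Gamma V^2\le S_1/2\pi$, and
$$\int_\Gamma|V_s|\,ds\le\sqrt{L\sR}+\int_\Gamma|j|\,ds\le C\sqrt{\sR+S_1+S_2}.$$
Therefore $|V|_\infty^2\le C(\sR+S_1+S_2)\le C(\sR+\sD+\sD|V|_\infty)$. As $\sD\le L$, this is the first assertion. The other two follow from \eqref{S} and the bound for $Q_i$.
\end{proof}

\subs{5.3 Absence of vacuum and of concentration}
By Lemma~\ref{lem:V} and (H4), $|V|_\infty$ is square integrable on bounded time intervals. This is critical for parabolic scaling. It yields integral bounds for all powers of the density, which we then use to improve the estimate for $V$.

\begin{prop}\label{prop:point}
Assume {\rm (H1)--(H4)}.
\begin{itemize}
\item[{\bf (i)}] For $a\in(0,1]$ there is $C_a$ such that $\sM_i/C_a\le\varrho_i(t)\le C_a\sM_i$ for $a\le t\le T$.
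\item[{\bf (ii)}] There is $C_0=C_0(L,d_2,\Omega)$ such that, if $1/L\le\varrho_1(0)\le L$, then
$$1/C_0\le\varrho_1(t)\le C_0,\qquad \varrho_2(t)\le C_0\max\varrho_2(0),\qquad 0\le t\le T.$$
\end{itemize}
\end{prop}

\begin{proof}
Let $g=1+|V|_\infty^2$, and let $v$ be a positive constant multiple of $\varrho_i$. For $|m|\ge2$ the function $z=v^{m/2}$ satisfies
$$\frac{d}{dt}|z|_2^2+4d_i\frac{m-1}{m}|\nabla z|_2^2=\pm(1-m)\int_\Gamma z^2V\,ds .$$
By the trace inequality,
\begin{equation}\label{moser}
\frac{d}{dt}|z|_2^2+d_i|\nabla z|_2^2\le Cm^2g\,|z|_2^2 .
\end{equation}
We first prove (i), and let the constants depend on $a$. By translation in time we may assume $a\le T\le1$, so that $\int_0^Tg\,dt\le C$. Take $v=\varrho_i/\sM_i$.

\smallskip\noindent
{\bf (a)} \emph{Integral bounds.} Suppose that $y\ge0$ satisfies
\begin{equation}\label{ode}
y'\le-cy^2+Cg(1+y)
\end{equation}
on $(t',T]$. Then $y(t)\le C/(t-t')$, because $\tilde y=(1+y)\exp(-C'\int_0^tg)$ satisfies $\tilde y'\le-c\tilde y^2/2$ for suitable $C'$. Since $|v|_1=1$, Nash's inequality gives $|v|_2^4\le C(1+|\nabla v|_2^2)$. So by \eqref{moser}, $y=|v|_2^2$ obeys \eqref{ode}, and $|v|_2\le C$ for $t\ge a/4$. At these times the set $\{v\ge1/(2|\Omega_i|)\}$, which carries at least half of the mass, has measure at least $c$.

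Let $\psi=-\log v$. Then $\partial_t\psi=d_i\Delta\psi-d_i|\nabla\psi|^2$ in $\Omega_i$, and $d_i\partial_\nu\psi=V$ on $\Gamma$. With \eqref{trace} we obtain
\begin{equation}\label{log}
|\Omega_i|\,\bar\psi'=-d_i|\nabla\psi|_2^2\pm\int_\Gamma(1+\psi-\bar\psi)V\,ds\le-\frac{d_i}2|\nabla\psi|_2^2+Cg .
\end{equation}
For $t\ge a/4$ we have $\psi\le C$ on a set of measure at least $c$, so Poincar\'e's inequality gives $\bar\psi\le C+C|\nabla\psi|_2$. Hence $y=\max\{\bar\psi,0\}$ obeys \eqref{ode}, and $\bar\psi\le C$ for $t\ge a/3$. Also $\bar\psi\ge\log|\Omega_i|\ge-C$ by Jensen's inequality.

Integrating \eqref{log}, we find a time in $[a/3,a/2]$ at which $|\psi|_{H^1_2}\le C$. At this time Trudinger's inequality bounds $\int e^{-m\psi}dx$ for every real $m$. By \eqref{moser} and Gronwall's lemma,
\begin{equation}\label{mom}
\int_{\Omega_i}v^m\,dx\le C_m,\qquad m\in\R,\quad a/2\le t\le T .
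\end{equation}

\noindent
{\bf (b)} \emph{A better bound for $V$.} We have $|\nabla\varrho_1^m|=|m|\,\varrho_1^{m-1/4}\cdot\varrho_1^{1/4}|u_1|$. H\"older's inequality and \eqref{mom} give $|\nabla\varrho_1^m|_3\le C_mQ_1^{1/4}$. We take $m=\pm5/2$ and use $W^1_3\hookrightarrow L_\infty$ to get
$$|\varrho_1|_\infty+|1/\varrho_1|_\infty\le C(1+\sR)^{1/10}.$$
As $S_i\le C(1+\sR)^{1/2}$, it follows that $|V|_2^2+|j|_2^2\le C(1+\sR)^{3/5}$. Consequently
\begin{equation}\label{Vs}
|V|_{H^1_2}^2\le C(1+\sR),\qquad |V|_\infty^2\le C|V|_2|V|_{H^1_2}\le C(1+\sR)^{4/5}.
\end{equation}
Thus $g$ is bounded in $L_{5/4}(a/2,T)$.

\smallskip\noindent
{\bf (c)} \emph{Iteration.} Let $m_k=2(6/5)^k$ and $t_k=a(3-2^{-k})/4$. Let $\Phi_k$ be the norm of $v$ in $L_{5m_k}(t_k,T;L_{m_k})$, and put $z=v^{m_k/2}$. We multiply \eqref{moser} by a cut-off function which rises from $0$ at $t_k$ to $1$ at $t_{k+1}$, and apply H\"older's inequality in time. This gives
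$$\sup_{[t_{k+1},T]}|z|_2^2+\int_{t_{k+1}}^T|z|_{H^1_2}^2\,dt\le C2^k\Big(\int_{t_k}^T|z|_2^{10}\,dt\Big)^{1/5}=C2^k\Phi_k^{m_k}.$$
Since $|z|_{12/5}^{12}\le C|z|_2^{10}|z|_{H^1_2}^2$, we get $\Phi_{k+1}\le(C2^k)^{1/m_k}\Phi_k$. The product of these factors converges, and $\Phi_0\le C$ by \eqref{mom}. Hence $v\le C$ for $t\ge3a/4$. The same argument applies to $1/v$, and (i) is proved.

\smallskip
For $t\ge1$, assertion (ii) follows from (i), so let $T\le1$. Take $v=\varrho_i/\max\varrho_i(0)$ for positive exponents $m$, and $v=\varrho_i/\min\varrho_i(0)$ for negative ones. Then $|z(0)|_2^2\le C$ for all $m$, and \eqref{moser} gives \eqref{mom} on all of $[0,T]$. By the assumption on $\varrho_1(0)$, step (b) applies on $[0,T]$. Step (c) applies with $t_k=0$, without cut-off, and with $\max\{1,\Phi_k\}$ in place of $\Phi_k$.
\end{proof}

\subs{5.4 Second derivatives}
In the rest of this section the constants may also depend on $a$ and $\sM_2$.

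\begin{prop}\label{prop:H2}
Assume {\rm (H1)--(H4)}, and let $a\in(0,1]$. Then for $a\le t\le T$
$$Y:=1+\sum_i|\nabla^2\varrho_i|_2^2+|V_s|_2^2\le C .$$
\end{prop}

\begin{proof}
For $t\ge a/2$ the functions $\varrho_i$, $1/\varrho_i$ and $\kappa$ are bounded, by Proposition~\ref{prop:point}. By (H3), $|\nabla\varrho_i|_2\le C$. The trace inequality and interpolation give
\begin{equation}\label{interp}
|V|_2^2+\sum_i\int_{\partial\Omega_i}|\nabla\varrho_i|^2\,ds\le CY^{1/2},\qquad |V|_\infty\le CY^{3/8}.
\end{equation}
Since $|\nabla^2\varrho_i|_2^2\le C(\sR+Q_i)$, Lemma~\ref{lem:V} and \eqref{Vs} show that
\begin{equation}\label{YR}
Y\le C(1+\sR).
\end{equation}
Let $f_i=\partial_t\varrho_i/\varrho_i$ and $\beta=\varrho_1/d_1-\varrho_2/d_2$, and define
$$Z=\frac12\sum_i\int_{\Omega_i}\varrho_if_i^2\,dx+\int_\Gamma\Big(\frac12V_s^2-\frac12\kappa^2V^2+\frac13\beta V^3\Big)ds .$$

\noindent
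{\bf (a)} \emph{$Z$ controls $Y$.} Two integrations by parts give Reilly's formula
$$|\nabla^2\varrho_i|_2^2=|\Delta\varrho_i|_2^2\pm\int_\Gamma\big(2\,\partial_s\varrho_i\,\partial_s(\partial_\nu\varrho_i)-\kappa|\nabla\varrho_i|^2\big)ds,$$
with the additional term $-\int_{\partial\Omega}\kappa_{\partial\Omega}|\nabla\varrho_2|^2ds$ for $i=2$. Here $d_i\Delta\varrho_i=\varrho_if_i$ and $d_i\partial_\nu\varrho_i=-\varrho_iV$. By \eqref{interp}, these boundary integrals and the last two terms of $Z$ are at most $CY^{7/8}$ in absolute value. Hence, for a suitable constant $C'$,
\begin{equation}\label{ZY}
cY\le Z+C'\le CY .
\end{equation}

\noindent
{\bf (b)} \emph{The derivative of $Z$.} We drop the index. Both $\varrho$ and $\varrho f$ solve the heat equation, so $(\partial_t-d\Delta)(\varrho f^2)=-2d\varrho|\nabla f|^2$. With the boundary conditions this gives
$$\frac12\frac{d}{dt}\int_{\Omega_i}\varrho f^2\,dx+d\int_{\Omega_i}\varrho|\nabla f|^2\,dx=\pm\int_\Gamma f\,d\varrho\,\partial_\nu f\,ds .$$
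On $\Gamma$ we have $d\,\nabla^2\varrho(\nu,\nu)=\varrho f-d\varrho_{ss}+\kappa\varrho V$. Taking the normal time derivative of $\varrho V+d\partial_\nu\varrho=0$, we therefore obtain
$$d\varrho\,\partial_\nu f=-\varrho\dot V-V\dot\varrho-\kappa\varrho V^2+d(V\varrho_s)_s,\qquad\mbox{where}\quad \dot\varrho=\varrho f-\varrho V^2/d .$$
By \eqref{kin}, $\varrho_1f_1-\varrho_2f_2=\dot\kappa+\beta V^2=-V_{ss}-\kappa^2V+\beta V^2$. So the terms with $\dot V$ can be combined, using
\begin{align*}
\int_\Gamma\dot V(\varrho_1f_1-\varrho_2f_2)\,ds&=\frac{d}{dt}\int_\Gamma\Big(\frac12V_s^2-\frac12\kappa^2V^2+\frac13\beta V^3\Big)ds\\
&\quad+\int_\Gamma\Big(\frac12\kappa VV_s^2+\kappa\dot\kappa V^2-\frac13\dot\beta V^3+\frac12\kappa^3V^3-\frac13\kappa\beta V^4\Big)ds .
\end{align*}
The functions $\dot\varrho_i$, $\dot\kappa$ and $\dot\beta$ are bounded by $C(|f_1|+|f_2|+V^2)$. With $X=\sum_i|\nabla f_i|_2$ we arrive at
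\begin{align*}
Z'+cX^2&\le C\int_\Gamma\Big(1+|V|^5+|V|V_s^2+(1+|V|)\sum_if_i^2\Big)ds\\
&\quad+C\sum_i\Big|\int_\Gamma f_i\,(V\partial_s\varrho_i)_s\,ds\Big| .
\end{align*}
We have $|f_i|_2^2\le CY$ and $\int_\Gamma f_i^2\,ds\le C(Y+Y^{1/2}X)$. By \eqref{interp}, the first integral is thus at most $C(Y^{13/8}+Y^{7/8}X)$. Functions in $H^1_2(\Gamma)$ are multipliers of $H^{1/2}_2(\Gamma)$, so each of the remaining integrals is bounded by
$$C|f_i|_{H^{1/2}_2(\Gamma)}\,|V\tau|_{H^1_2(\Gamma)}\,|\nabla\varrho_i|_{H^{1/2}_2(\Gamma)}\le C(X+Y^{1/2})Y .$$
Young's inequality now gives $Z'\le CY^2$.

\smallskip\noindent
{\bf (c)} By \eqref{YR} and \eqref{ZY}, $(\log(Z+C'))'\le C(1+\sR)$. By \eqref{YR} and (H4), the interval $[t-a/2,t]$ contains a time at which $Y\le C$. We integrate from this time to $t$ and use (H4) once more.
\end{proof}

\subs{5.5 Compactness}
A small gain of regularity is still needed to reach the state manifold. It comes from the intermediate Schauder estimate for the Neumann problem \cite[Chapters IV and V]{Lie96}, which reads as follows. Let $\alpha\in(0,1)$, and let $v$ be a classical solution of the heat equation in a space-time domain whose lateral boundary is of class $C^{(1+\alpha)/2,1+\alpha}$. Then, away from the initial time, $|\nabla v(t)|_{C^\alpha}$ is bounded in terms of $\sup|v|$, the $C^{\alpha/2,\alpha}$-norm of $\partial_\nu v$, and the regularity constants of the boundary.

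\begin{prop}\label{prop:comp}
Fix $L$, $a\in(0,1]$ and, in the case of \eqref{V2}, also $d_2$, $\Omega$ and $\sM_2$. Then the states at times $t\in[a,T]$ of all solutions satisfying {\rm (H1)--(H4)} lie in one compact subset of $\cSM$.
\end{prop}

\begin{proof}
For $t\ge a/2$ we know that $\kappa$ and $1/\varrho_i$ are bounded, that $\varrho_i$ is bounded in $H^2_2$, and that $V$ is bounded in $H^1_2$. In particular $V$ is bounded. So the disc $B(x_0,3/(4L^2))$, with $x_0$ from Section 5.1, stays in the convex hull of $\Gamma$ during a time interval of length $c$ around any given time.

By \eqref{conv}, on this interval $\Gamma(t)$ is a radial graph about $x_0$ whose radius function is bounded in $C^2$ and Lipschitz in time. Its angular derivative is then $1/2$-H\"older in time. We pull $\varrho_i$ back to a fixed domain by a radial deformation. The resulting function is bounded in $H^2_2$ and Lipschitz in time with values in $L_2$.

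To its differences in time we apply the inequalities
$$|z|_\infty\le C|z|_2^{1/2}|z|_{H^2_2}^{1/2},\qquad |\nabla z|_{L_2(\partial\Omega_i)}\le C|z|_2^{1/4}|z|_{H^2_2}^{3/4}.$$
They show that $\varrho_i$ is $1/2$-H\"older in time with values in $L_\infty$, and that $V=-\partial_\nu\varrho_1/\varrho_1$ is $1/4$-H\"older with values in $L_2$. Being bounded in $H^1_2$, $V$ is then $1/8$-H\"older with values in $L_\infty$. Hence $\partial_\nu\varrho_i=-\varrho_iV/d_i$ is bounded in $C^{1/8,1/4}$, and the Schauder estimate bounds $\nabla\varrho_i(t)$ in $C^{1/4}$ for $t\ge a$.

H\"older's inequality, applied to differences in space, shows that $H^1_2\cap C^{1/4}\hookrightarrow W^\theta_p$ for
$$\theta<\frac2p+\frac14\Big(1-\frac2p\Big)=\frac7{12}.$$
We choose $\theta=4/7$, which is larger than $1-2/p=5/9$. Then $\varrho_i$ is bounded in $W^{1+\theta}_p$. As $\kappa=\varrho_1-\varrho_2$, the curve $\Gamma$ is bounded in $W^{3+\theta-1/p}_p$. These spaces embed compactly into $W^{2-2/p}_p$ and $W^{4-3/p}_p$, respectively. Also $H^1_2(\Gamma)$ embeds compactly into $W^{2-6/p}_p(\Gamma)$, since $2-6/p<1/2+1/p$.

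By Section 5.1 and Proposition~\ref{prop:point}, limits of such states have embedded interfaces in $\bar B(0,L)$ and positive densities. The compatibility conditions pass to the limit. So these limits belong to $\cSM$.
\end{proof}

\section{Global Behaviour}

\subs{6.1 The drop in vacuum}
We identify a state $(\varrho,\Gamma)$ with the measure $\varrho\chi_{\Omega_1}dx$. The following is our main result.

\begin{thm}\label{thm:main}
Consider problem \eqref{V1} for an ideal gas.
\begin{itemize}
\item[{\bf (i)}] For every initial state in $\cSM$ the solution exists for all $t\ge0$. It is smooth for $t>0$, and its density and curvature are bounded from above and below by positive constants. It converges in $\cSM$ to the equilibrium disc $\mu_*$ with the same mass and barycentre, and $\sD(t)$ and $W(\mu_t,\mu_*)$ decay exponentially.
\item[{\bf (ii)}] For every $\mu_0\in\cP$ the weak solution satisfies $\mu_t\in\cSM$ for all $t>0$. Hence it is a smooth classical solution on $(0,\infty)$, with positive density and strictly convex interface, and it converges as in {\rm (i)}.
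\end{itemize}
\end{thm}

\begin{proof}
{\bf (i)} The energy is nonincreasing, and the barycentre is constant by \eqref{bary}. So \eqref{jensen} gives (H1). Theorem~\ref{thm:id} gives
$$\sD(t)+2\int_0^t\sR\,dt'=\sD(0),$$
and thus (H3) and (H4). The constant $L$ is independent of $T<t_+$. By Proposition~\ref{prop:comp} the orbit is relatively compact, and so $t_+=\infty$. The bounds for $\varrho$ and $\kappa$ follow from Proposition~\ref{prop:point}(ii), after enlarging $L$.

Since $\int\varrho u\,dx=0$, these bounds and Poincar\'e's inequality yield
$$\sD\le\int_{\Omega_1}\varrho|u-\bar u|^2\,dx\le C\sR .$$
Hence $\sD'\le-c\sD$. By Theorem~\ref{thm:weak}, $\mu_t\to\mu_*$ in $\cP$, and $W(\mu_t,\mu_*)\le\int_t^\infty\sqrt{\sD}\,dt'$ decays exponentially. As the orbit is relatively compact, the convergence also holds in $\cSM$.

\smallskip\noindent
{\bf (ii)} The states of mass $\sM$ are dense in $\cP$. Indeed, let $\varrho\ge0$ be smooth, of mass $\sM$, and compactly supported in $B(0,R)$. Choose a smooth positive function $\omega$ on $\bar B(0,R)$ with mass $\ve\sM$ and boundary value $1/R$. Then $(1-\ve)\varrho+\omega$ defines a state, which tends to $\varrho$ as $\ve\to0$.

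So let $\mu^k_0\in\cSM$ converge to $\mu_0$ in $\cP$. The corresponding solutions $\mu^k$ are global by (i), and $\mu^k_t\to\mu_t$ by the contraction property. Fix $a\in(0,1]$. By \eqref{decay}, $\sE(\mu^k_a)-\min\sE\le C/a$ with $C$ independent of $k$. The dissipation $\sD^k=-\frac{d}{dt}\sE(\mu^k_t)$ is nonincreasing, so $\sD^k(2a)\le C/a^2$.

From time $2a$ on, (H1), (H3) and (H4) therefore hold with $L$ independent of $k$. By Proposition~\ref{prop:comp} the states $\mu^k_{3a}$ lie in a compact subset of $\cSM$, and so $\mu_{3a}\in\cSM$. By uniqueness of weak solutions, $\mu$ coincides from then on with the classical solution starting at $\mu_{3a}$. Since $a$ is arbitrary, (ii) follows.
\end{proof}

\subs{6.2 The two-phase problem}
For two gases the right-hand side of \eqref{id} has no favourable sign. If the ambient pressure is small, it can be compensated by the entropy of the ambient gas.

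\begin{thm}\label{thm:two}
For every $N\ge1$ there is $L\ge1$ with the following property. For each $d_2>0$ and each bounded smooth domain $\Omega\supset\bar B(0,3L)$ there is $\ve>0$ such that every initial state of \eqref{V2} with
$$1/N\le\varrho_1(0)\le N,\qquad \sD(0)\le N,\qquad b(0)=0,\qquad \varrho_2(0)\le\ve$$
generates a global solution. This solution is smooth for $t>0$, its interface is strictly convex, and $\sD(t)$ decays exponentially. It converges in $\cSM$ to an equilibrium, consisting of a circle and constant densities.
\end{thm}

The drop need not be close to a disc. In fact, let $(\varrho,\Gamma)$ be any state of \eqref{V1} with barycentre $0$. Choose $q>0$ in $W^{2-2/p}_p(\Omega_2)$, constant near $\partial\Omega$, with $q=\varrho$ and $d_2\partial_\nu q=\partial_\nu\varrho$ on $\Gamma$. Then, in a sufficiently large container, the theorem applies to $((1+\lambda)\varrho,\lambda q,\Gamma)$ for all small $\lambda>0$.

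\begin{proof}
{\bf (a)} Let $\ve\le1/2N$. Then $1/2N\le\kappa\le N$ on $\Gamma(0)$. So $|\Gamma(0)|\le4\pi N$, and $\Omega_1(0)$ contains a disc of radius $1/N$. Hence $\sM_1$, $1/\sM_1$ and $\sE(0)$ are bounded from above in terms of $N$. Since $\sM_2\le\ve|\Omega|$, for small $\ve$ we have at all times
$$\int_{\Omega_2}\varrho_2\log\varrho_2\,dx\ge\sM_2\log(\sM_2/|\Omega|)\ge-1 .$$
By \eqref{jensen}, the last three conditions in (H1) hold on $[0,t_+)$ with some $L=L(N)\ge2N+2$.

Let $C_0\ge N$ be as in Proposition~\ref{prop:point}(ii), put $K=2C_0$, and assume $K\ve\le\delta$. Consider the inequalities
\begin{equation}\label{boot}
1/K\le\varrho_1\le K,\qquad \varrho_2\le K\ve,\qquad \sD\le N+2,\qquad |b|\le L/2 .
\end{equation}
They are strict at $t=0$. We assume them on $[0,T]$ and show that they are strict there, if $\ve$ is small independently of $T$. They imply (H1)--(H3), so Lemma~\ref{lem:V} is available. Note that $K$ depends only on $L$, $d_2$ and $\Omega$. The same is true of all constants in steps (b) and (c).

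\smallskip\noindent
{\bf (b)} The right-hand side of \eqref{id} is at most $2K\ve S_1+CS_2$. By Lemma~\ref{lem:V} and Young's inequality,
\begin{equation}\label{D2}
\sD'+\sR\le C\ve\sD_1+C\sD_2 .
\end{equation}
From \eqref{trace} and the Cauchy--Schwarz inequality we get
\begin{equation}\label{osc}
|\varrho_2-\bar\varrho_2|_2+\int_\Gamma|\varrho_2-\bar\varrho_2|\,ds\le C\sqrt{\sM_2\sD_2}\le C\sqrt{\ve\sD_2}.
\end{equation}
So $|b'|\le C\sqrt{\ve\sD_2}$ by \eqref{bary}. Poincar\'e's inequality and Lemma~\ref{lem:V} now give
\begin{equation}\label{D1}
\sD_1\le\int_{\Omega_1}\varrho_1|u_1-\bar u_1|^2dx+\sM_1|b'|^2\le C(\sR+\sD_2),\qquad |V|_\infty^2\le C(\sR+\sD_2).
\end{equation}
Let ${\sf H}=\int_{\Omega_2}\varrho_2\log(\varrho_2/\bar\varrho_2)\,dx\ge0$. From $\log y\le y-1$ and \eqref{osc} we obtain
$${\sf H}\le|\varrho_2-\bar\varrho_2|_2^2/\bar\varrho_2\le C\sD_2,\qquad {\sf H}(0)\le\sM_2\log(\ve/\bar\varrho_2(0))\le\ve|\Omega| .$$
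By \eqref{ent}, \eqref{osc} and \eqref{D1},
$${\sf H}'=-\sD_2+\int_\Gamma(\varrho_2-\bar\varrho_2)V\,ds\le-\sD_2+C\sqrt\ve\,(\sR+\sD_2).$$
Set ${\sf F}=\sD+C_1{\sf H}$, where $C_1$ exceeds the constant in \eqref{D2} by $1$. For small $\ve$ we conclude that
$${\sf F}'\le-\frac12(\sR+\sD_2)\le-c\,{\sf F},\qquad {\sf F}(0)\le N+1 .$$

\noindent
{\bf (c)} It follows that on $[0,T]$
$$\sD\le(N+1)e^{-ct},\qquad \int_0^T\sR\,dt\le2N+2\le L,\qquad |b|\le C\sqrt\ve .$$
In particular (H4) holds, and Proposition~\ref{prop:point}(ii) gives $2/K\le\varrho_1\le K/2$ and $\varrho_2\le K\ve/2$. So for small $\ve$ all inequalities in \eqref{boot} are strict. By continuity they hold on $[0,t_+)$, and so do (H1)--(H4). Moreover $\kappa\ge1/K-K\ve>0$.

\smallskip\noindent
{\bf (d)} By Proposition~\ref{prop:comp} the orbit is relatively compact, and $t_+=\infty$. Every limit point has $\sD=0$, so its densities are constant and its interface is a circle. The centre is $\lim_{t\to\infty}b(t)$, which exists because $b'$ decays exponentially. The radius $R$ satisfies
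$$\frac{\sM_1}{\pi R}-\frac{\sM_2R}{|\Omega|-\pi R^2}=1,$$
and the left-hand side is strictly decreasing in $R$. Thus there is only one limit point, and the solution converges to it.
\end{proof}

We close with the limits of the method. It is planar, since only in the plane is the perimeter linear under Minkowski addition. It also depends on the form of Darcy's law chosen in Section 2; other permeabilities produce a cubic term without a sign in \eqref{id}. Nothing is claimed here about two-phase flows with large ambient pressure, or about flows with phase transition.

\end{document}
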